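\documentclass[a4paper,11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,titlesec}
\titleformat{\section}{\normalfont\scshape\centering}{\thesection}{1em}{}
\titleformat{\subsection}{\bfseries}{\thesubsection}{1em}{}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}

\title{\large ROTH'S THEOREM FOR PRIMES REPRESENTED BY SPARSE POLYNOMIALS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study three term progressions in sets of primes whose density is a negative power of their size. We prove that every relatively dense set of primes of the form $x^2+(y^3+z^3)^2$ contains infinitely many such progressions. The same holds for the primes $p=x^2+y^2$ with $y\leq p^{\theta}$, for any $\theta>\frac14$. The method thus reaches sets with $n^{3/4+\varepsilon}$ elements up to $n$, whereas the Tomas--Stein argument stops at $n^{4/5}$. The Friedlander--Iwaniec primes $x^2+y^4$ lie exactly at our limit, and for them we obtain progressions up to an error $p^{\varepsilon}$. The main new ingredient is a large values estimate for sumsets, which also gives an essentially sharp third moment bound for exponential sums over $x^2+y^4$ with arbitrary bounded coefficients.
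\end{abstract}

\section{Introduction}

Denote by $\mathscr{M}$ the set of primes of the form $x^2+(y^3+z^3)^2$ with $x,y,z$ positive integers. Merikoski \cite{Mer} proved that this set is infinite. It has only about $n^{5/6}/\log n$ elements up to $n$, but we show that Roth's theorem holds in it.

\begin{theorem}\label{t_cubes}
Every subset of $\mathscr{M}$ of positive relative upper density contains infinitely many non-trivial three term arithmetic progressions.
\end{theorem}

We are not aware of an earlier proof that $\mathscr{M}$ itself contains infinitely many progressions. Roth's theorem was proved for the set of all primes by Green \cite{Gre} and for Chen primes by Green and Tao \cite{GT}. Grimmelt \cite{Gri} solved the ternary Goldbach problem for the primes $x^2+\ell^2$ with $\ell$ prime. All these sets have density at least a negative power of $\log n$. Among sets that are sparse by a power of $n$, the Piatetski-Shapiro primes with exponent close to $1$ were treated by Mirek \cite{Mir} and, for longer progressions, by Shao and Sun \cite{SS}.

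Our method also applies to sets considerably sparser than $\mathscr{M}$.

\begin{theorem}\label{t_sector}
Let $\frac14<\theta\leq\frac12$, and let $\mathscr{G}_\theta$ be the set of primes $p=x^2+y^2$ with $1\leq y\leq p^{\theta}$. Every subset of $\mathscr{G}_\theta$ of positive relative upper density contains infinitely many non-trivial three term arithmetic progressions.
\end{theorem}

The set $\mathscr{G}_\theta$ has $n^{1/2+\theta+o(1)}$ elements up to $n$, so the exponent can be arbitrarily close to $\frac34$. This is the exponent of the set $\mathscr{F}$ of primes $x^2+y^4$, whose infinitude is due to Friedlander and Iwaniec \cite{FI}. Conlon \cite[Problem 3.4]{Con} asks for a proof that $\mathscr{F}$ contains infinitely many three term progressions. He notes that the known sparse triangle removal lemma \cite{KRSS} reaches only sets of size about $n^{4/5}$. We fall short of solving his problem, but we solve it up to an arbitrarily small power.

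\begin{theorem}\label{t_FI}
Let $\varepsilon>0$. Every subset of $\mathscr{F}$ of positive relative upper density contains infinitely many triples $p_1<p_2<p_3$ with
\[
|p_1-2p_2+p_3|\leq (p_3-p_1)^{\varepsilon}.
\]
\end{theorem}

As a byproduct of the proofs, we obtain the following restriction estimate.

\begin{theorem}\label{t_moment}
For any $Y\geq1$, $\varepsilon>0$ and complex numbers $|\omega(x,y)|\leq1$,
\[
\int_0^1\Big|\sum_{x\leq Y^2}\sum_{y\leq Y}\omega(x,y)e\big(\alpha(x^2+y^4)\big)\Big|^3d\alpha\ll_\varepsilon Y^{5+\varepsilon}.
\]
\end{theorem}

The exponent $5$ is optimal, as one sees by taking $\omega=1$ and $\alpha$ near $0$. Interpolating between the second and fourth moments gives only $Y^{11/2+\varepsilon}$.

The proofs of Theorems \ref{t_cubes}--\ref{t_FI} use the transference principle of Green \cite{Gre} and Green and Tao \cite{GT}. It requires a majorant whose Fourier coefficients are small away from the origin, and a restriction estimate with an exponent \emph{below} $3$. The second requirement is the difficulty. Suppose a set has $n^{\gamma}$ elements up to $n$, and its exponential sum saves $n^{\sigma}$ on the minor arcs. The Tomas--Stein argument then gives the exponent $2+2(1-\gamma)/\sigma$. Since $\sigma\leq\gamma/2$, this is below $3$ only if $\gamma>\frac45$. For $\mathscr{M}$ it would require $\sigma>\frac13$, which is far more than Weyl's inequality provides.

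We use instead that the values of our polynomials form a sumset of the squares and a set of small additive energy. If an exponential sum over such a sumset is large at many frequencies, then each translate of the squares produces a vector on which one and the same Gram matrix is large. This matrix has few large eigenvalues, so the vectors must be correlated. A positivity argument shows that they cannot be too correlated. No Weyl sum estimate is needed for this step.

Playing a multiplicity against a trace is a familiar device, used for instance by Sarnak and Xue \cite{SX}. The positivity argument is modelled on the energy bounds for Dirichlet polynomials of Heath-Brown and of Guth and Maynard; see \cite{GM}. The passage to a residue class is adapted from Browning and Prendiville \cite{BP}, the sieve weights are the smoothed Selberg weights of \cite[Appendix D]{GT2}, and the largest Fourier coefficients are handled by Bourgain's method \cite{Bou}.

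\subsection{Structure of the proofs}

Section \ref{s_large} proves the large values estimate, Proposition \ref{p_large}, and deduces Theorem \ref{t_moment}. In Section \ref{s_deduce} we derive Theorems \ref{t_cubes}--\ref{t_FI} from a general result, Theorem \ref{t_general}. Section \ref{s_major} constructs the majorant and states the two estimates needed for transference, Propositions \ref{p_fourier} and \ref{p_restr}. Theorem \ref{t_general} is deduced from them in Section \ref{s_transfer}, and they are proved in Sections \ref{s_fourier} and \ref{s_restr}, respectively.

\subsection{Notation}

We write $e(\alpha)=e^{2\pi i\alpha}$, $\Z_N=\Z/N\Z$, and $\|\alpha\|$ for the distance from $\alpha$ to $\Z$. The letter $p$ denotes a prime, and $\E$ denotes the average over a finite set. For $f:\Z_N\to\mathbb{C}$ we put $\widehat f(\xi)=\E_{n}f(n)e(\xi n/N)$. An \emph{arc of length $\ell$} in $\Z_N$ is the set of $\xi$ for which $\xi/N$ lies in a given arc of $\mathbb{R}/\Z$ of length $\ell$. Bounds involving $\varepsilon$ hold for every fixed $\varepsilon>0$, with implied constants depending on $\varepsilon$.

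\section{A large values estimate for sumsets}\label{s_large}

\begin{proposition}\label{p_large}
Let $\mathcal U\subset\Z_N$ have $A\geq2$ elements, and let $\kappa\geq1$ be such that every non-zero $h\in\Z_N$ has at most $\kappa A^2/N$ representations $h=u-u'$ with $u,u'\in\mathcal U$. Let $\mathcal Y$ be a finite set, let $v:\mathcal Y\to\Z_N$, and let $L\geq1$ be an integer. Denote by $\mathcal E$ the probability that
\[
v(y_1)+v(y_2)-v(y_3)-v(y_4)=h_1-h_2\quad\text{in }\Z_N,
\]
where $y_i\in\mathcal Y$ and $h_i\in\{1,\dots,L\}$ are uniform and independent. Put $\Delta=N\mathcal E/A$. For complex numbers $|\omega(u,y)|\leq1$, set
\[
F(\xi)=\E_{u\in\mathcal U}\E_{y\in\mathcal Y}\,\omega(u,y)\,e\Big(\frac{\xi(u+v(y))}{N}\Big).
\]
Then for every arc $I$ of length $\frac1{2L}$ and every $0<V\leq1$,
\[
\#\{\xi\in I:\ |F(\xi)|\geq V\}\ll(\kappa\Delta)^{1/2}V^{-3}+\kappa V^{-8/3},
\]
with an absolute implied constant.
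\end{proposition}

\begin{proof}
Let $\mathcal R$ be the set being counted and suppose $R=|\mathcal R|\geq1$. Put $\Phi(h)=\E_{\xi\in\mathcal R}e(\xi h/N)$, so that $\sum_h|\Phi(h)|^2=N/R$.

Let $\pi_1$ and $\pi_2$ be the distributions of $h_1-h_2$ and $v(y_1)-v(y_2)$. For a symmetric probability measure $\pi$ on $\Z_N$, write $\pi^*(\zeta)=\sum_h\pi(h)e(\zeta h/N)$. Both $\pi_1^*$ and $\pi_2^*$ take values in $[0,1]$. Moreover, $\pi_1^*(\zeta)\geq4/\pi^2>\frac13$ for $\zeta\in I-I$, and
\[
\mathcal E=\sum_h(\pi_1*\pi_2)(h)\pi_2(h)=\frac1N\sum_\zeta\pi_1^*(\zeta)\pi_2^*(\zeta)^2 .
\]
We shall estimate from above and below the quantity
\[
D=\E_{\xi,\xi'\in\mathcal R}\pi_2^*(\xi-\xi')=\E_{y,y'\in\mathcal Y}|\Phi(v(y)-v(y'))|^2.
\]

\textbf{An upper bound for $D$.} Expanding the square gives $|F(\xi)|^2=\sum_h\Psi(h)e(\xi h/N)$. Separating the terms with $u=u'$ from the others, we see that
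\[
|\Psi(h)|\leq\frac{\pi_2(h)}{A}+\frac\kappa N .
\]
Let $\pi$ be a symmetric probability measure with $\pi^*\geq0$. Average the identity
\[
\sum_\zeta\pi^*(\zeta)|F(\xi+\zeta)|^2=N\sum_h\pi(h)\Psi(h)e(\xi h/N)
\]
over $\xi\in\mathcal R$, and keep on the left only the terms with $\xi+\zeta\in\mathcal R$. This gives
\begin{equation}\label{e_test}
RV^2\,\E_{\xi,\xi'\in\mathcal R}\pi^*(\xi-\xi')\leq\frac NA\sum_h\pi(h)\pi_2(h)+\kappa\sum_h\pi(h)|\Phi(h)|.
\end{equation}
Take $\pi=\pi_1*\pi_2$. The average on the left is at least $D/3$. By the Cauchy--Schwarz inequality, the last sum is at most $(\sum_h\pi(h)|\Phi(h)|^2)^{1/2}=(\E_{\xi,\xi'}\pi^*(\xi-\xi'))^{1/2}\leq D^{1/2}$. Hence
\begin{equation}\label{e_upper}
\tfrac13RV^2D\leq\Delta+\kappa D^{1/2}.
\end{equation}

\textbf{The case $V^2\leq2/A$.} Take $\pi=\pi_1$ in \eqref{e_test}. By Cauchy--Schwarz,
\[
\sum_h\pi_1(h)\pi_2(h)=\frac1N\sum_\zeta\pi_1^*(\zeta)\pi_2^*(\zeta)\leq\mathcal E^{1/2},
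\]
so $\frac13RV^2\leq(N/A)^{1/2}\Delta^{1/2}+\kappa$. Some non-zero $h$ lies in $\mathcal U-\mathcal U$, so $N\leq\kappa A^2$, and thus $N/A\leq2\kappa V^{-2}$. We get $R\ll(\kappa\Delta)^{1/2}V^{-3}+\kappa V^{-2}$, which suffices.

\textbf{A lower bound for $D$.} Assume from now on that $V^2>2/A$. Choose $|c_\xi|=1$ with $c_\xi F(\xi)=|F(\xi)|$. Equip the space of functions on $\mathcal R$ with the inner product $\langle a,b\rangle=\E_{\xi\in\mathcal R}a(\xi)\overline{b(\xi)}$, and consider the unit vectors
\[
a_u(\xi)=e(-\xi u/N),\qquad b_y(\xi)=c_\xi\, e(\xi v(y)/N).
\]
We have $V\leq\E_{\xi\in\mathcal R}c_\xi F(\xi)=\E_{u,y}\omega(u,y)\langle b_y,a_u\rangle$. Therefore
\[
V^2\leq\E_{u,y}|\langle b_y,a_u\rangle|^2=\operatorname{tr}(ST),
\]
where $S=\E_u\langle\cdot,a_u\rangle a_u$ and $T=\E_y\langle\cdot,b_y\rangle b_y$ are positive semidefinite. Note that $\operatorname{tr}T=1$ and $\operatorname{tr}T^2=D$.

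The non-zero eigenvalues of $S$ are those of the matrix $A^{-1}(\Phi(u-u'))_{u,u'\in\mathcal U}$. The diagonal entries of this matrix equal $1/A$, and the squared absolute values of its other entries add up to at most
\[
\frac1{A^2}\cdot\frac{\kappa A^2}{N}\sum_h|\Phi(h)|^2=\frac\kappa R .
\]
Hence the eigenvalues $\lambda_i$ of $S$ satisfy $\sum_i\max(\lambda_i-1/A,0)^2\leq\kappa/R$. Let $t_i\geq0$ be the diagonal entries of $T$ in an orthonormal eigenbasis of $S$. Then $\sum_it_i=1$ and $\sum_it_i^2\leq D$, so
\[
V^2\leq\sum_i\lambda_it_i\leq\frac1A+\Big(\frac{\kappa D}{R}\Big)^{1/2}.
\]
Since $V^2>2/A$, we conclude that
\begin{equation}\label{e_lower}
RV^4\leq4\kappa D.
\end{equation}

\textbf{Concluding the proof.} By \eqref{e_upper}, either $RV^2D\leq6\Delta$ or $R^2V^4D\leq36\kappa^2$. Inserting \eqref{e_lower}, we obtain $R^2V^6\leq24\kappa\Delta$ in the first case and $R^3V^8\leq144\kappa^3$ in the second.
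\end{proof}

\begin{proof}[Proof of Theorem \ref{t_moment}]
We may assume that $Y\geq2$ is an integer. Take $N=10Y^4$, $\mathcal U=\{x^2:1\leq x\leq Y^2\}$, $v(y)=y^4$ for $1\leq y\leq Y$, and $L=1$. The divisor bound gives $\kappa\ll Y^\varepsilon$ and $\mathcal E\ll Y^{-2+\varepsilon}$, so $\Delta\ll Y^\varepsilon$. Apply Proposition \ref{p_large} to two arcs covering $\Z_N$, and sum over dyadic $V\in[1/N,1]$. This gives $\sum_\xi|F(\xi)|^3\ll Y^\varepsilon$, uniformly in $\omega$.

Write $\alpha=(\xi+t)/N$ with $0\leq t<1$, and absorb $e(t(x^2+y^4)/N)$ into $\omega$. The integral is then $\ll(Y^3)^3N^{-1}Y^\varepsilon\ll Y^{5+\varepsilon}$.
\end{proof}

\section{Deducing Theorems \ref{t_cubes}--\ref{t_FI} from a general result}\label{s_deduce}

Let $b$ be a polynomial with integer coefficients in the variables $y=(y^{(1)},\dots,y^{(s)})$, and write
\[
P(x,y)=x^2+b(y)^2.
\]

\begin{definition}
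We call $b$ \emph{regular} if for all primes $p\geq5$, all $j\geq1$ and all $a$ with $p\nmid a$,
\[
\E_{y\in(\Z/p^j\Z)^s}\,e\big(ab(y)^2/p^j\big)\ll_bp^{-j/4}.
\]
\end{definition}

Given $Y$ and $H$, let $E(H)$ be the number of integer points $y_1,\dots,y_4\in[1,Y]^s$ with
\[
|b(y_1)^2+b(y_2)^2-b(y_3)^2-b(y_4)^2|<H.
\]

\begin{theorem}\label{t_general}
Let $b$ be regular, let $0<\delta,\eta<\frac1{10}$ and $C\geq1$, and let $X$ be large in terms of $b,\delta,\eta,C$. Let $Y\geq X^\eta$ be such that $|b|\leq CX$ on $[0,Y]^s$. Let $1\leq H\leq X^{1/10}$, and assume that
\begin{equation}\label{e_energy}
E(H)\leq HY^{4s}X^{-1-\eta}.
\end{equation}
Let $\mathcal A$ be a set of primes such that $P(x,y)\in\mathcal A$ for at least $\delta XY^s/\log X$ integer points $(x,y)\in[1,X]\times[1,Y]^s$. Then there are $p_1<p_2<p_3$ in $\mathcal A$ with
\[
p_3-p_1\geq X^{1/4}\qquad\text{and}\qquad|p_1-2p_2+p_3|<H.
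\]
\end{theorem}

For $H=1$ the conclusion is an exact progression. We first check that our polynomials are regular.

\begin{lemma}\label{l_regular}
The polynomials $y$, $y^2$ and $y^3+z^3$ are regular.
\end{lemma}

\begin{proof}
For the first two, use the bound $\E_{y\bmod q}e(ay^k/q)\ll_kq^{-1/k}$ for $(a,q)=1$ \cite[Theorem 4.2]{Vau}.

Let $b=y^3+z^3$. Let $T_j$ be the average in question, and let $T_j^*$ be the contribution to it of the pairs $(y,z)\not\equiv(0,0)\pmod p$. The gradient of $b$ does not vanish modulo $p$ at such pairs, so Hensel's lemma gives
\[
T_j^*=p^{-2}\sum_{c\bmod p}n(c)\ \E_{\substack{t\bmod p^j\\ t\equiv c\ (p)}}e(at^2/p^j),
\]
where $n(c)$ counts the non-zero solutions of $b\equiv c\pmod p$. We have $n(0)\leq3p$, and $n(c)=p+O(p^{1/2})$ for $c\neq0$ by Hasse's bound. Hence $T_1^*\ll p^{-1/2}$. For $j\geq2$ the inner average vanishes unless $c=0$, when it has modulus $p^{1-j/2}$. Thus $T_j^*\ll p^{-j/2}$ for all $j$. Sorting $(y,z)$ by the power of $p$ dividing both coordinates,
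\[
T_j\ll\sum_{0\leq i<j/6}p^{-2i}p^{-(j-6i)/2}+p^{-2\lceil j/6\rceil}\ll p^{-j/3}.\qedhere
\]
\end{proof}

We also note that if $b^2$ takes each value $O(X^\varepsilon)$ times on the integer points of $[1,Y]^s$, then
\begin{equation}\label{e_E1}
E(1)\ll X^\varepsilon Y^{2s}.
\end{equation}
Indeed, by the divisor bound a non-zero integer has $O(X^\varepsilon)$ representations as $b(y_1)^2-b(y_3)^2$, while zero has $O(X^\varepsilon Y^s)$.

\begin{proof}[Proof of Theorem \ref{t_cubes} assuming Theorem \ref{t_general}]
Take $b=y^3+z^3$ and $Y=X^{1/3}$. By \cite[Theorem 2]{Mer}, there are $\asymp XY^2/\log X$ triples of positive integers $(x,y,z)$ for which $P$ is a prime not exceeding $X^2$. The equation $y_1^3+z_1^3=y_2^3+z_2^3$ has $O(Y^{4/3+\varepsilon})$ non-trivial solutions in $[1,Y]$ \cite{HB}, and a prime has $O(1)$ representations as a sum of two squares. Hence $|\mathscr M\cap[1,X^2]|\gg XY^2/\log X$.

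A subset $\mathcal A$ of positive relative upper density therefore satisfies the last hypothesis of Theorem \ref{t_general} for some $\delta>0$ and arbitrarily large $X$. Since $y+z$ divides $b$, the divisor bound shows that \eqref{e_E1} applies. It gives \eqref{e_energy} with $H=1$ and $\eta=\frac1{20}$. The resulting progressions have $p_3-p_1\to\infty$, so there are infinitely many.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_sector} assuming Theorem \ref{t_general}]
Take $b=y$ and $Y=X^{2\theta}$. Harman and Lewis \cite{HL} proved that, for large $n$, a sector of angle $\gamma\geq n^{-0.381}$ contains $\gg n\gamma/\log n$ Gaussian primes of norm at most $n$. With $n=X^2$ and $\gamma=n^{\theta-1/2}$, this gives $|\mathscr G_\theta\cap[1,X^2]|\gg XY/\log X$. Since $4\theta>1$, the bound \eqref{e_E1} gives \eqref{e_energy} with $H=1$ and a small $\eta>0$. We conclude as before.
\end{proof}

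\begin{proof}[Proof of Theorem \ref{t_FI} assuming Theorem \ref{t_general}]
We may assume $\varepsilon\leq\frac13$. Take $b=y^2$, $Y=X^{1/2}$ and $H=X^{\varepsilon/4}$. By \cite[Theorem 1]{FI}, we have $|\mathscr F\cap[1,X^2]|\gg XY/\log X$.

Robert and Sargos \cite[Theorem 2]{RS} showed that, for every $\varepsilon'>0$, the inequality $|y_1^4+y_2^4-y_3^4-y_4^4|\leq H'$ has $O(Z^{\varepsilon'}(Z^2+H'))$ solutions in integers $Z<y_i\leq2Z$. With $H'=\lceil2H\rceil$ we have
\[
E(H)\leq2H'\int_0^1\big|\E_{1\leq h\leq H'}e(\alpha h)\big|^2\Big|\sum_{y\leq Y}e(\alpha y^4)\Big|^4d\alpha .
\]
Splitting the sum over $y$ dyadically and using Minkowski's inequality, we get $E(H)\ll X^{1+\varepsilon'}$. Thus \eqref{e_energy} holds with $\eta=\varepsilon/8$. Theorem \ref{t_general} now gives triples with $|p_1-2p_2+p_3|<X^{\varepsilon/4}\leq(p_3-p_1)^\varepsilon$.
\end{proof}

\begin{remark}
For $b=y^2$ and $H=1$, condition \eqref{e_energy} fails by just the factor $X^{\eta+o(1)}$. Correspondingly, Proposition \ref{p_large} gives the restriction exponent $3$ and nothing smaller. This is why our argument does not give exact progressions in $\mathscr F$.
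\end{remark}

\section{Constructing the majorant}\label{s_major}

The rest of the paper is devoted to Theorem \ref{t_general}. Let $w$ be a large integer, to be chosen in Section \ref{s_transfer}. Implied constants may depend on $b,\delta,\eta,C$, but they depend on $w$ only when this is indicated. The number $X$ is large in terms of all of these.

\subsection{Passing to a residue class}

Let $g(p)$ be the proportion of $(x,y)$ modulo $p$ with $p\mid P(x,y)$. A regular polynomial is non-zero, so $p\mid b(y)$ for a proportion $O(1/p)$ of all $y$. With $\chi_4$ the non-principal character modulo $4$, it follows that $g(p)=(1+\chi_4(p))/p+O(p^{-2})$. Also $g(2)=\frac12$ and $g(p)\leq2/p$. Hence
\begin{equation}\label{e_mertens}
\prod_{p\leq t}(1-g(p))\asymp\frac1{\log t}\qquad(t\geq2).
\end{equation}

Put $W=\prod_{p\leq w}p^w$, and divide the points $(x,y)$ into $K=W^{2s+1}$ classes
\[
x\equiv x_0\pmod W,\qquad y\equiv y_0\pmod{W^2},
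\]
with $x_0$ and the coordinates of $y_0$ in $[1,W]$ and $[1,W^2]$, respectively. By \eqref{e_mertens}, $P$ is coprime to $W$ on $\asymp K/\log w$ classes. The other classes contain $O_w(Y^s)$ points with $P$ prime.

Fix $0<\rho\leq1$. Apply the Selberg sieve \cite[Chapter 7]{Opera} with the primes in $(w,X^{\eta/10}]$. It shows that each class contains
\[
\ll\rho\,\frac{XY^s}{K}\cdot\frac{\log w}{\log X}
\]
points of $[1,\rho X]\times[1,Y]^s$ with $P$ prime, the implied constant being independent of $\rho$.

We use this twice. First, we choose $\rho$ small, independently of $w$, so that the points with $x\leq\rho X$ make up at most a quarter of those in the hypothesis on $\mathcal A$. Second, there are $O(2^{-w}K)$ classes with $p^{w-1}\mid x_0$ for some $p\leq w$, and these contain at most another quarter once $w$ is large. By the pigeonhole principle, we may fix a class such that $p^{w-1}\nmid x_0$ for all $p\leq w$ and
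\begin{equation}\label{e_dense}
\#\{(x,y)\text{ in the class}:\ \rho X\leq x\leq X,\ y\in[1,Y]^s,\ P(x,y)\in\mathcal A\}\gg\frac{XY^s}{K}\cdot\frac{\log w}{\log X}.
\end{equation}

Put $d_0=(x_0,W)$, $M=2d_0W$ and $k=W/(2d_0)$. Then $M\mid W^2$, and
\begin{equation}\label{e_unit}
p\mid k\quad\text{and}\quad p\nmid x_0/d_0\qquad\text{for every }p\leq w.
\end{equation}
For $x=x_0+Wx'$ and $y=y_0+W^2y'$, define
\[
u(x)=\frac{x^2-x_0^2}{M}=\frac{x_0}{d_0}x'+kx'^2,\qquad v(y)=\frac{b(y)^2-b(y_0)^2}{M},\qquad m(x,y)=u(x)+v(y).
\]
These are polynomials in $x',y'$ with integer coefficients, and $P(x,y)=Mm(x,y)+P(x_0,y_0)$.

Let $\Omega$ be the set of points of our class in $[1,2X]\times[1,Y]^s$. Choose a prime $N\asymp X^2/M$ with $|u|,|v|\leq N/50$ on $\Omega$.

\subsection{The sieve weights}

Set
\[
Q=X^{\eta/10},\qquad z=Q^{1/100},\qquad c_X=\frac{\log z}{\log w}.
\]
Fix a smooth real function $\chi$ supported on $[-1,1]$ with $\chi(0)=1$. Fix also a smooth $\psi:\mathbb R\to[0,1]$ supported on $[\rho/2,2]$ and equal to $1$ on $[\rho,1]$. Put $\lambda_d=\mu(d)\chi(\log d/\log z)1_{(d,W)=1}$, and define on $\Omega$
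\[
\nu_0(x,y)=c_X\,\psi\Big(\frac xX\Big)\Big(\sum_{d\mid P(x,y)}\lambda_d\Big)^2,\qquad f_0(x,y)=c_X\,1_{\rho X\leq x\leq X}\,1_{P(x,y)\in\mathcal A}.
\]
Then $0\leq f_0\leq\nu_0$, and $\E_\Omega f_0\gg1$ by \eqref{e_dense}. We transfer these functions to $\Z_N$ by setting
\[
f(n)=N\,\E_\Omega f_0\,1_{m\equiv n\ (N)},\qquad\nu(n)=N\,\E_\Omega\nu_0\,1_{m\equiv n\ (N)}.
\]
Thus $\widehat f(\xi)=\E_\Omega f_0\,e(\xi m/N)$ and $\widehat\nu(\xi)=S(\xi/N)$, where
\[
S(\alpha)=\E_\Omega\,\nu_0\,e(\alpha m).
\]

We say that $\alpha$ lies on a \emph{major arc} if $\alpha=a/q+\beta$ with $(a,q)=1$, $q\leq Q$ and $|\beta|\leq Q/X^2$. Otherwise it lies on a \emph{minor arc}. The two estimates we need are the following.

\begin{proposition}\label{p_fourier}
On the minor arcs, $S(\alpha)\ll_wQ^{-1/5}$. On the major arcs,
\[
S(\alpha)\ll1_{(q,W)=1}\,q^{-7/10}(1+N|\beta|)^{-2}+O_w(Q^{-1/5}).
\]
\end{proposition}

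\begin{proposition}\label{p_restr}
Let $L=\lceil H/(4M)\rceil$ and $r=3-\eta/4$. For every arc $I$ of length $\frac1{2L}$,
\[
\sum_{\xi\in I}|\widehat f(\xi)|^r\ll1.
\]
\end{proposition}

\section{The transference argument}\label{s_transfer}

\begin{proof}[Proof of Theorem \ref{t_general} assuming Propositions \ref{p_fourier} and \ref{p_restr}]
Put $f_1(n)=\E_{0\leq h<L}f(n-h)$. Then $|\widehat{f_1}(\xi)|\ll|\widehat f(\xi)|(1+L\|\xi/N\|)^{-1}$. Covering $\Z_N$ by $2L$ arcs and applying Proposition \ref{p_restr} to each, we get
\begin{equation}\label{e_lr}
\sum_{\xi\in\Z_N}|\widehat{f_1}(\xi)|^r\ll1.
\end{equation}

Let $\vartheta>0$ be small, and define
\[
\Gamma=\{\xi:|\widehat{f_1}(\xi)|\geq\vartheta\},\qquad B=\{n\in\Z_N:\|\xi n/N\|\leq\vartheta\text{ for all }\xi\in\Gamma\}.
\]
By \eqref{e_lr}, $|\Gamma|\ll\vartheta^{-3}$. The pigeonhole principle then gives $N/|B|\ll_\vartheta1$, uniformly in $w$. Put
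\[
f_2(n)=\E_{a,a'\in B}f_1(n+a-a'),\qquad\varphi(\xi)=|\E_{a\in B}e(\xi a/N)|^2.
\]
We have $\widehat{f_2}=\widehat{f_1}\varphi$, with $0\leq\varphi\leq1$ everywhere and $\varphi=1+O(\vartheta)$ on $\Gamma$. Hence $\widehat{f_1}-\widehat{f_2}\ll\vartheta$ everywhere.

Proposition \ref{p_fourier} implies that
\[
\widehat\nu(\xi)\ll(1+N\|\xi/N\|)^{-2}+w^{-7/10}+O_w(Q^{-1/5}).
\]
Since $0\leq f\leq\nu$ and $\sum_\xi\varphi(\xi)=N/|B|$, Fourier inversion gives
\[
0\leq f_2(n)\leq\sum_\xi|\widehat\nu(\xi)|\varphi(\xi)\ll1+\big(w^{-7/10}+O_w(Q^{-1/5})\big)\frac N{|B|}.
\]
We choose $w$ large in terms of $\vartheta$. Then $f_2\ll1$, with a constant independent of $\vartheta$. Also $\E f_2=\E_\Omega f_0\gg1$.

For $i=1,2$ write
\[
\Lambda(f_i)=\E_{n,d\in\Z_N}f_i(n)f_i(n+d)f_i(n+2d)=\sum_\xi\widehat{f_i}(\xi)^2\widehat{f_i}(-2\xi).
\]
Varnavides' form of Roth's theorem \cite{Var} states that a subset of $\Z_N$ of density at least $\delta'$ contains $\gg_{\delta'}N^2$ three term progressions, trivial ones included. Applied to a level set of $f_2$, it gives $\Lambda(f_2)\gg1$, independently of $\vartheta$.

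Both $|\widehat{f_2}|$ and $|\widehat{f_1}-\widehat{f_2}|$ are at most $|\widehat{f_1}|$. H\"older's inequality and \eqref{e_lr} therefore give
\[
|\Lambda(f_1)-\Lambda(f_2)|\ll\max_\xi|\widehat{f_1}(\xi)-\widehat{f_2}(\xi)|^{3-r}\sum_\xi|\widehat{f_1}(\xi)|^r\ll\vartheta^{3-r}.
\]
Fixing $\vartheta$ small enough, we obtain $\Lambda(f_1)\gg1$.

We next remove the progressions with small difference. By \eqref{e_energy}, the polynomial $b^2$ takes each value at most $E(H)^{1/4}\leq Y^sX^{-9/40}$ times. As a prime has $O(1)$ representations as a sum of two squares, $f_1\ll_wX^{31/40}\log X$. The terms with $|d|\leq X^{1/4}$ thus contribute to $\Lambda(f_1)$ at most
\[
\ll_wX^{1/4}N^{-1}(X^{31/40}\log X)^2\ll_wX^{-1/5}(\log X)^2 .
\]

The support of $f_1$ lies in $[-N/10,N/10]$, so a progression modulo $N$ in it is a progression of integers. Hence there are primes $p_i=Mm_i+P(x_0,y_0)\in\mathcal A$ and integers $0\leq h_i<L$ such that the numbers $m_i+h_i$, $i=1,2,3$, form a progression with difference greater than $X^{1/4}$. Since $L\leq X^{1/10}$, we have $p_1<p_2<p_3$ and $p_3-p_1\geq X^{1/4}$. Finally,
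\[
|p_1-2p_2+p_3|=M|h_1-2h_2+h_3|\leq2M(L-1)<H.\qedhere
\]
\end{proof}

\section{Restriction theory for the values of $P$}\label{s_restr}

\begin{proof}[Proof of Proposition \ref{p_restr} assuming Proposition \ref{p_fourier}]
For $0<V\leq1$, let $\mathcal R$ be the set of $\xi\in I$ with $|\widehat f(\xi)|\geq V$, and put $R=|\mathcal R|$. We have $|\widehat f|\leq S(0)\ll1$, and the frequencies with $|\widehat f(\xi)|\leq1/X$ contribute at most $NX^{-r}\ll1$. It therefore suffices to show that the sum of $RV^r$ over dyadic $V\in[1/X,1]$ is bounded. Put $V_0=Q^{-1/100}$.

\textbf{The range $1/X\leq V\leq V_0$.} We apply Proposition \ref{p_large} with $\mathcal U$ the set of values of $u$ on $\Omega$, with the function $v$ above, and with $\omega=f_0/c_X$. Thus $F=\widehat f/c_X$ and $A\asymp X/W$.

Since $|u|\leq N/50$, a congruence $u(x_1)-u(x_2)\equiv h\pmod N$ determines $x_1^2-x_2^2$. The divisor bound therefore allows us to take $\kappa\ll_wX^\varepsilon$. If $v(y_1)+v(y_2)-v(y_3)-v(y_4)\equiv h_1-h_2\pmod N$, then this is an equality of integers. As $M(L-1)<H$, the quadruple $(y_1,\dots,y_4)$ is counted by $E(H)$. By \eqref{e_energy},
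\[
\mathcal E\ll_w\frac{E(H)}{LY^{4s}}\ll_wX^{-1-\eta},\qquad\text{so}\qquad\Delta\ll_wX^{-\eta}.
\]
Proposition \ref{p_large} now gives $R\ll_wX^\varepsilon(X^{-\eta/2}V^{-3}+V^{-8/3})$, whence
\[
RV^r\ll_wX^\varepsilon\big(X^{-\eta/4}+V_0^{1/4}\big).
\]
For small $\varepsilon$, the sum over dyadic $V$ in this range is $o(1)$.

\textbf{The range $V_0\leq V\leq1$.} Suppose $R\geq1$, and choose $|c_\xi|=1$ with $c_\xi\widehat f(\xi)=|\widehat f(\xi)|$. Since $f_0\leq\nu_0$, the Cauchy--Schwarz inequality gives
\[
V^2\leq S(0)\,\E_\Omega\,\nu_0\big|\E_{\xi\in\mathcal R}c_\xi e(\xi m/N)\big|^2\ll\E_{\xi,\xi'\in\mathcal R}\Big|S\Big(\frac{\xi-\xi'}N\Big)\Big|.
\]
We insert Proposition \ref{p_fourier}. The terms $O_w(Q^{-1/5})$ are $o(V^2)$. The major arcs with $q>Q_0:=C_1V^{-20/7}$ can also be absorbed into the left-hand side if $C_1$ is a large enough constant. H\"older's inequality with exponent $\frac{10}7$ then gives
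\[
V^{20/7}\ll\E_{\xi,\xi'\in\mathcal R}\sum_{q\leq Q_0}\frac1q\sum_{a\bmod q}\Big(1+N\Big\|\frac{\xi-\xi'}N-\frac aq\Big\|\Big)^{-2}.
\]
The formula for the Poisson kernel shows that
\[
(1+N\|\alpha\|)^{-2}\asymp\frac1N\sum_{h\in\Z}e^{-|h|/N}e(h\alpha).
\]
Put $\Phi(h)=\E_{\xi\in\mathcal R}e(\xi h/N)$ and $t(h)=\#\{q\leq Q_0:q\mid h\}$. Summing over $a$, we obtain
\begin{equation}\label{e_bourgain}
V^{20/7}\ll\frac1N\sum_{h\in\Z}e^{-|h|/N}t(h)|\Phi(h)|^2.
\end{equation}
By periodicity and Parseval's identity, $N^{-1}\sum_he^{-|h|/N}|\Phi(h)|^2\ll1/R$. Since $Q_0^{100}\leq N$, we also have
\[
\frac1N\sum_he^{-|h|/N}t(h)^{100}\ll\sum_{q_1,\dots,q_{100}\leq Q_0}\Big(\frac1{[q_1,\dots,q_{100}]}+\frac1N\Big)\ll Q_0^\varepsilon .
\]
As $|\Phi|\leq1$, H\"older's inequality in \eqref{e_bourgain} gives $V^{20/7}\ll V^{-\varepsilon}R^{-99/100}$. Hence $R\ll V^{-2.9}$. Since $r>2.9$, the sum of $RV^r$ over dyadic $V$ in this range is $O(1)$.
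\end{proof}

\section{Exponential sums over the majorant}\label{s_fourier}

It remains to prove Proposition \ref{p_fourier}. Expanding the square, and writing $\ell=[d,d']\leq z^2$, we have
\begin{equation}\label{e_expand}
S(\alpha)=c_X\sum_{d,d'\leq z}\lambda_d\lambda_{d'}\,\E_\Omega\,\psi(x/X)\,1_{\ell\mid P}\,e(\alpha m).
\end{equation}

\subsection{Minor arcs}

Fix $d,d',y$ and the class of $x'$ modulo $\ell$. What remains in \eqref{e_expand} is a smoothly weighted quadratic Weyl sum of length $Z\asymp X/(W\ell)$, with leading coefficient $\alpha k\ell^2$. By Dirichlet's theorem, there are coprime $a_1,q_1$ with
\[
q_1\leq X^2Q^{-1/2},\qquad|\alpha k\ell^2-a_1/q_1|\leq Q^{1/2}/(q_1X^2).
\]
If $q_1\leq Q^{1/2}$, then $q_1k\ell^2\leq Q$, and $\alpha$ lies on a major arc. So on the minor arcs $q_1>Q^{1/2}$. Weyl's inequality \cite[Lemma 2.4]{Vau} and partial summation bound the sum by
\[
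\ll Z^{1+\varepsilon}\Big(\frac1{q_1}+\frac1Z+\frac{q_1}{Z^2}\Big)^{1/2}\ll_wZX^\varepsilon z^2Q^{-1/4}.
\]
Summing over $d$ and $d'$ gives $S(\alpha)\ll_wX^\varepsilon z^4Q^{-1/4}\ll Q^{-1/5}$.

\subsection{Major arcs}

Let $\alpha=a/q+\beta$ lie on a major arc. Since $|b|\leq CX$ on $[0,Y]^s$, the polynomial $t\mapsto b(Yt)$ has coefficients $O(X)$. The first derivatives of $b^2$ are thus $O(X^2/Y)$ on this box. It follows that $\psi(x/X)e(\beta m)$, viewed as a function of real $(x',y')$, has first derivatives $O_w(QX^{-\eta})=O_w(Q^{-9})$.

Split the range of $(x',y')$ into cubes of side $q\ell\leq Qz^2$. The incomplete cubes make up a proportion $O_w(q\ell X^{-\eta})$. From \eqref{e_expand} we get
\[
S(\alpha)=\mathfrak S\cdot\E_\Omega\,\psi(x/X)e(\beta m)+O_w(Q^{-1}),
\]
where
\[
\mathfrak S=c_X\sum_{d,d'}\lambda_d\lambda_{d'}\,\E_{(x',y')\bmod q\ell}\,1_{\ell\mid P}\,e(am/q).
\]
For fixed $y$, we replace the average over $x$ by an integral. As $\psi$ vanishes near $0$ and $N\asymp X^2/M$, integrating by parts twice gives
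\[
\E_\Omega\,\psi(x/X)e(\beta m)\ll\Big|\int\psi(t)e(\beta X^2t^2/M)\,dt\Big|+O_w(Q/X)\ll(1+N|\beta|)^{-2}+O_w(Q/X).
\]
It therefore suffices to prove that
\begin{equation}\label{e_singular}
\mathfrak S\ll1_{(q,W)=1}\,q^{-7/10}.
\end{equation}

Write $e^t\chi(t)=\int_{\mathbb R}\phi(\tau)e^{-i\tau t}\,d\tau$ with $\phi$ a Schwartz function. Put $\sigma=(1+i\tau)/\log z$ and $\sigma'=(1+i\tau')/\log z$, so that $\chi(\log d/\log z)=\int\phi(\tau)d^{-\sigma}d\tau$. The resulting sum over $d,d'$ converges absolutely, because $g(p)\leq2/p$. By the Chinese remainder theorem,
\[
\mathfrak S=c_X\iint\phi(\tau)\phi(\tau')\prod_pE_p\ d\tau\,d\tau'.
\]
Here, if $p^j\,\|\,q$ with $j\geq0$, then for some $a_p$ coprime to $p$,
\[
E_p=\E_{(x',y')\bmod p^{j+1}}\big(1-1_{p>w}\,\gamma_p\,1_{p\mid P}\big)e(a_pm/p^j),\qquad\gamma_p=1-(1-p^{-\sigma})(1-p^{-\sigma'}).
\]
Note that $|\gamma_p|\leq3p^{-1/\log z}$. We consider three cases.

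\textbf{Case 1: $p\leq w$.} If $j=0$, then $E_p=1$. If $j\geq1$, then \eqref{e_unit} shows that $x'\mapsto(x_0/d_0)x'+kx'^2$ permutes the residues modulo $p^j$, so $E_p=0$. Thus $\mathfrak S=0$ unless $(q,W)=1$.

\textbf{Case 2: $p>w$ and $j\geq1$.} The numbers $W$ and $M$ are invertible modulo $p$, so we may average over $(x,y)$ and replace $m$ by a unit multiple of $P$. The bound for quadratic Gauss sums and the regularity of $b$ give
\[
\E_{(x,y)\bmod p^j}\,e(a'P/p^j)\ll p^{-3j/4}\qquad(p\nmid a').
\]
The same bound holds with the factor $1_{p\mid P}$ inserted. For $j=1$ this follows from $g(p)\leq2/p$. For $j\geq2$ we expand $1_{p\mid P}$ in additive characters modulo $p$, which changes $a'$ by multiples of $p^{j-1}$. Hence $E_p\ll p^{-3j/4}$.

\textbf{Case 3: $p>w$ and $j=0$.} Now $E_p=1-g(p)\gamma_p$. The primes $p>z$ contribute $O(1)$ to the product, since $\sum_{p>z}p^{-1-1/\log z}\ll1$. For $p\leq z$, put $T=2+|\tau|+|\tau'|$. Then $|1-p^{-\sigma}|\leq\min(2,T\log p/\log z)$, and likewise for $\sigma'$, so
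\[
|E_p|\leq(1-g(p))\Big(1+O\Big(\frac1p\min\Big(1,\frac{T\log p}{\log z}\Big)^2\Big)\Big).
\]
The error terms add up to $O(\log T)$. By \eqref{e_mertens}, the product over all primes in Case 3 is therefore
\[
\ll T^{O(1)}\frac{\log w}{\log z}\prod_{p\mid q}2 .
\]

We combine the three cases and integrate against the rapidly decaying function $\phi(\tau)\phi(\tau')$. This gives $\mathfrak S\ll1_{(q,W)=1}\,q^{-3/4+\varepsilon}$, which implies \eqref{e_singular}. This completes the proof of Proposition \ref{p_fourier}, and with it the proofs of Theorem \ref{t_general} and Theorems \ref{t_cubes}--\ref{t_FI}.\qed

\end{document}
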